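\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\MC}{\textsc{MaxCut}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\mono}{\operatorname{mono}}
\newcommand{\fpras}{\mathsf{FPRAS}}
\newcommand{\fptas}{\mathsf{FPTAS}}
\newcommand{\TreeD}{\mathbb{T}_{\Delta}}

\title{Hardness of Approximate Counting for Antiferromagnetic Spin Systems Inside the Tree Uniqueness Region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For antiferromagnetic 2-spin systems, the uniqueness threshold of the infinite $\Delta$-regular tree separates the parameters for which the partition function can be efficiently approximated on $\Delta$-regular graphs from those for which this is NP-hard. Galanis, \v{S}tefankovi\v{c} and Vigoda defined antiferromagnetic multi-spin systems and, under additional conditions, proved hardness for them in the non-uniqueness region. This raises the question of whether the tree determines the computational threshold throughout their class.

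We prove that it does not. For every sufficiently large $\Delta$ we construct an antiferromagnetic system that has strong spatial mixing on \emph{every} tree, of any degree, and whose partition function on triangle-free $\Delta$-regular graphs cannot be approximated within an exponential factor unless NP=RP. A simple three-spin example shows that the converse implication fails as well.

The hardness cannot come from random bipartite gadgets, since these have a single dominant phase. We instead couple a nearly critical Ising antiferromagnet to a high-temperature Potts antiferromagnet whose marginals are sensitive to $4$-cycles. The Ising spins order on complete bipartite graphs, and no boundary condition orders them on a tree.
\end{abstract}

\section{Introduction}

\subsection{Background}

A $q$-spin system is given by a symmetric $q\times q$ interaction matrix $\B$ with non-negative entries and a vector of positive external fields $(\lambda_1,\dots,\lambda_q)$. On a graph $G=(V,E)$, a configuration $\sigma:V\rightarrow[q]$ has weight
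\[
\prod_{v\in V}\lambda_{\sigma(v)}\prod_{\{u,v\}\in E}B_{\sigma(u)\sigma(v)}.
\]
The total weight is the partition function $Z_G^{\B}$, and normalizing by it gives the Gibbs distribution $\mu_G^{\B}$. All fields equal $1$ unless we say otherwise. On $\Delta$-regular graphs the fields can be absorbed into $\B$.

For antiferromagnetic 2-spin systems, such as the hard-core model, the complexity of approximating $Z_G^{\B}$ is decided on the infinite $\Delta$-regular tree $\TreeD$. In the interior of the uniqueness region of $\TreeD$ there is an $\fptas$ for $\Delta$-regular graphs \cite{Weitz,SST,LLY}. In the non-uniqueness region there is no $\fpras$ unless NP=RP \cite{Sly10,SS,GSV16}. Moreover, if uniqueness holds with a gap on the regular trees of all degrees, then there is an $\fptas$ for all graphs \cite{LLY}.

Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV} began the extension of this theory to more than two spins. They call a system with irreducible $\B$ \emph{antiferromagnetic} if $\B$ has one positive and $q-1$ negative eigenvalues. This class contains the antiferromagnetic 2-spin systems, colorings and the antiferromagnetic Potts model. Their hardness theorem applies when the \emph{dominant phases}, the maximizers of the first moment on random $\Delta$-regular bipartite graphs, are unbalanced between the two sides and satisfy further symmetry and non-degeneracy conditions. These hypotheses imply non-uniqueness on $\TreeD$.

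Later work on the algorithmic side has been consistent with the 2-spin picture. The uniqueness threshold of the antiferromagnetic Potts model on $\TreeD$ is now known, and it coincides with the hardness threshold that \cite{GSV} established for even $q$ \cite{WXY}. Correlation decay on trees gives rapid mixing on graphs of large girth \cite{CLMM}. For colorings with $(1+o(1))\Delta$ colors, girth five suffices \cite{CL}; see \cite{Yang} for recent progress on general graphs. We address the general question: \emph{is the tree threshold the computational threshold for every antiferromagnetic spin system?}

\subsection{Main Results}

\subsubsection{Hardness in the Uniqueness Region}

We work with a standard strengthening of uniqueness. A system with positive interaction matrix has \emph{strong spatial mixing} on a family of finite trees if there are $C>0$ and $\kappa<1$ with the following property. Let $v$ be a vertex of a tree in the family, and let $\tau,\tau'$ be configurations on the same set of vertices which agree at all vertices at distance less than $\ell$ from $v$. Then the marginals at $v$ conditioned on $\tau$ and on $\tau'$ are within total variation distance $C\kappa^{\ell}$.

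\begin{theorem}\label{thm:main}
There are absolute constants $c,\varepsilon>0$ and $\Delta_0$ such that, for every $\Delta\geq\Delta_0$, there is an antiferromagnetic system with $16\Delta$ spins, positive rational interactions and no external fields that satisfies the following.
\begin{enumerate}
\item\label{it:ssm} It has strong spatial mixing on the trees of maximum degree at most $(1+c)\Delta$. In particular, it has a unique Gibbs measure on $\TreeD$.
\item\label{it:hard} Unless \emph{NP=RP}, no randomized polynomial-time algorithm approximates its partition function within a factor $2^{\varepsilon n}$ on $n$-vertex triangle-free $\Delta$-regular graphs.
\end{enumerate}
\end{theorem}

Item~\ref{it:ssm} implies that the tree recursions have exactly one fixpoint. By \cite[Theorem 4.1]{GSV}, the system therefore has a single dominant phase, and this phase is balanced. So random bipartite gadgets do not exhibit the phase coexistence used in \cite{Sly10,SS,GSV}.

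One might still hope that correlation decay on trees of much larger degree would suffice for an algorithm. Adding one spin to the system rules this out.

\begin{theorem}\label{thm:alltrees}
For every $\Delta\geq\Delta_0$ there is an antiferromagnetic system with external fields that has strong spatial mixing on the family of all finite trees and satisfies Item~\ref{it:hard} of Theorem~\ref{thm:main}, with $\varepsilon/2$ in place of $\varepsilon$.
\end{theorem}

\subsubsection{Tractability in the Non-Uniqueness Region}

The other half of the 2-spin dichotomy also fails, for a much simpler reason: a fixpoint of the tree recursions can be far from dominant. This phenomenon is familiar from ferromagnetic systems. We record an antiferromagnetic instance, which shows that the hypotheses of the general theorem of \cite{GSV} cannot be replaced by non-uniqueness alone.

\begin{proposition}\label{prop:easy}
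For every sufficiently large $\Delta$ there is an antiferromagnetic $3$-spin system with external fields that has more than one semi-translation invariant Gibbs measure on $\TreeD$, and whose partition function admits an $\fptas$ on graphs of maximum degree $\Delta$.
\end{proposition}

\subsubsection{Scope and Related Work}

These results answer the general question negatively in both directions. They do not settle the conjecture that the tree threshold is the computational threshold for the Potts model itself. They do show that a proof of that conjecture must use more than antiferromagnetism and correlation decay on trees. Our hard systems have many spins and large degree, and our hard instances contain $4$-cycles. We do not know whether any of these features can be avoided.

The closest earlier result is due to Sly \cite{Sly08}, who constructed a multi-spin system with uniqueness on a regular tree and non-uniqueness on another regular graph of the same degree. We take from that work the idea that short cycles can shift spin frequencies enough to cause a phase transition. It does not address strong spatial mixing or computational hardness. Liu and Pernice \cite{LP} found obstacles to Weitz's reduction for a class of multi-spin systems that includes the ferromagnetic Potts model, and gave evidence that the antiferromagnetic Potts model avoids them.

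Two further ingredients have precedents. Lemma~\ref{lem:biclique} is a variant of the fact that $K_{\Delta,\Delta}$ maximizes the hard-core occupancy fraction \cite{DJPR}. Dense gadgets with mean-field phases were used for hardness in \cite{GJ,GKK}.

\subsection{Proof Approach}

A spin in our system consists of a \emph{color} and an \emph{Ising spin}. Half of the colors are \emph{active} and interact as in the antiferromagnetic Potts model. The others are \emph{inert}. The colors alone satisfy Dobrushin's condition and have no phase transition on any graph of maximum degree $\Delta$. However, there are $\Theta(\Delta)$ active colors, and this multiplicity lets $4$-cycles change their density by a constant. The density is $\rho_T$ on the tree and $\rho_K>\rho_T$ on $K_{\Delta,\Delta}$.

The Ising spins have coupling $J/\Delta$, and a vertex with an active color interacts more strongly by a factor $1+\delta$. This is a single weak mode, which for large $\Delta$ behaves as in mean-field theory on both graphs. It orders when $J(1+2\delta\rho)>1$, up to $O(\delta^2)$, where $\rho$ is the density of active colors. We choose $J$ so that this holds for $\rho_K$ and fails for $\rho_T$. The interaction matrix is the all-ones matrix minus a positive definite matrix, so it is antiferromagnetic.

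The obstacle to strong spatial mixing is that a boundary condition can raise the density of active colors at a vertex above $\rho_K$. This is only possible if the color marginals of its children are even further from the fixpoint. We use a norm that charges each vertex for its distance from the fixpoint, and show that the tree recursion contracts in this norm. For the reduction, we replace each vertex of a cubic graph by a complete bipartite graph and connect these gadgets sparsely. The free energy then determines the maximum cut up to a small error.

\subsection{Paper Outline}

Section~\ref{sec:system} defines the system and proves that $\rho_K>\rho_T$. Section~\ref{sec:tree} analyzes the tree recursions and proves Item~\ref{it:ssm} of Theorem~\ref{thm:main}. Section~\ref{sec:reduction} gives the reduction and proves Item~\ref{it:hard}. Theorem~\ref{thm:alltrees} and Proposition~\ref{prop:easy} are proved in Sections~\ref{sec:alltrees} and~\ref{sec:easy}.

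Throughout, $O(\cdot)$ and $\Theta(\cdot)$ hide absolute constants, independent of $\delta$, $\Delta$ and the graph. Logarithms are natural.

\section{The Spin System}\label{sec:system}

\subsection{The Color Model}

Let $k=4\Delta$. The colors are $[2k]$, and a color $x$ is active if $x\leq k$. Write $\chi(x)$ for the indicator that $x$ is active. The \emph{color model} has interaction matrix
\[
A_{xy}=1-\tfrac12\,\chi(x)\,\one[x=y].
\]
Given the colors of the neighbors of a vertex, an inert color has weight $1$, and an active color that appears $j$ times among the neighbors has weight $2^{-j}$. The total weight lies in $[k,2k]$. Adding or deleting a neighbor changes one weight by at most $1/2$, so it changes the conditional distribution by at most $1/(2k)$ in total variation. Recoloring a neighbor changes it by at most $1/k$. The following consequences are standard.

\begin{lemma}\label{lem:dobrushin}
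Let $G$ have maximum degree at most $\Delta$, and let $x\sim\mu_G^{\A}$.
\begin{enumerate}
\item\label{it:conc} If changing $x_v$ changes $F(x)$ by at most $c_v$, then $\log\E e^{F-\E F}\leq\sum_vc_v^2$ and $\Var F\leq2\sum_vc_v^2$.
\item\label{it:comp} If $v$ lies in an induced copy of $K_{N,N}$, then $\E\chi(x_v)$ is within $(\Delta-N)/\Delta$ of its value on the graph $K_{N,N}$.
\item\label{it:fpras} There is an $\fpras$ for $Z_G^{\A}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf C$ be the adjacency matrix of $G$ divided by $k$, and let $\mathbf D=\sum_{j\geq0}\mathbf C^j$. The row sums and the spectral norm of $\mathbf D$ are at most $4/3$. The matrix $\mathbf C$ bounds Dobrushin's interdependence matrix, also after conditioning on any set of vertices. Dobrushin's comparison theorem \cite[Theorem 8.20]{Georgii} states that if the single-site conditional distributions of a second measure differ from ours by at most $b_u$ in total variation at each $u$, then the two expectations of $F$ differ by at most $\sum_{v,u}c_vD_{vu}b_u$.

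For Item~\ref{it:conc}, reveal the colors one at a time, as in \cite{Kulske}. By the comparison theorem, the martingale increment at $w$ lies in an interval of length at most $\sum_vc_vD_{vw}$. Hoeffding's lemma gives $\log\E e^{F-\E F}\leq\frac18(\frac43)^2\sum_vc_v^2$. The variance bound follows by applying this to $tF$ and letting $t\rightarrow0$.

For Item~\ref{it:comp}, condition on the colors outside the copy and apply the comparison theorem with $b_u=(\Delta-N)/(2k)$.

For Item~\ref{it:fpras}, the Glauber dynamics mixes rapidly on every subgraph of $G$ by path coupling \cite{BD}. Adding an edge $\{u,v\}$ multiplies the partition function by the expectation of $A_{x_ux_v}\in[\frac12,1]$, which can be estimated by sampling. We add the edges one at a time.
\end{proof}

\subsection{Complete Bipartite Graphs Versus the Tree}

Let $\rho_T\in(0,\frac12)$ be the solution of
\begin{equation}\label{eq:rhoT}
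\frac{\rho}{1-\rho}=e^{-\rho/8}.
\end{equation}
This is the fixpoint equation for the density of active colors on $\TreeD$ in the limit $\Delta\rightarrow\infty$. Let $\rho_K=\rho_K(\Delta)$ be the probability that a given vertex of $K_{\Delta,\Delta}$ has an active color in the color model.

\begin{lemma}\label{lem:biclique}
There is an absolute constant $\gamma\in(0,1)$ such that $\rho_K\geq\rho_T+\gamma$ for all sufficiently large $\Delta$.
\end{lemma}

\begin{proof}
Let $\ell_x$ and $r_x$ count the vertices of color $x$ on the left and right sides. Set
\[
W=k+\sum_{x\leq k}2^{-\ell_x},\qquad X=2^{-\ell_1},\qquad g=\E X,\qquad \rho=\frac{g}{1+g}.
\]
Given the left side, the right vertices are independent, and each takes the active color $x$ with probability $2^{-\ell_x}/W$. We have $\E W=k(1+g)$, and $\Var W=O(\Delta)$ by Item~\ref{it:conc} of Lemma~\ref{lem:dobrushin}. Since $W\in[k,2k]$, it follows that
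\[
\rho_K=\E\big[1-k/W\big]=\rho+O(\Delta^{-1/2}).
\]
The two sides are symmetric, so also
\[
g=\E\,2^{-r_1}=\E\Big(1-\frac{X}{2W}\Big)^{\Delta}=\E\exp\Big(-\frac{X}{8(1+g)}\Big)+O(\Delta^{-1/2}).
\]
The function $t\mapsto\exp(-t/(8(1+g)))$ has second derivative at least $1/300$ on $[0,1]$. Hence
\begin{equation}\label{eq:jensengap}
\frac{\rho}{1-\rho}=g\geq e^{-\rho/8}+\frac{\Var X}{600}-O(\Delta^{-1/2}).
\end{equation}

It remains to bound $\Var X$ from below. Since $\E r_1\leq\Delta/k=1/4$, we have $r_1=0$ with probability at least $3/4$. Given any such coloring of the right side, $\ell_1$ is binomial with $\Delta$ trials and success probability in $[\frac1{8\Delta},\frac1{4\Delta}]$. So $X$ takes each of the values $1$ and $1/2$ with probability at least $1/15$, and $\Var X\geq1/900$.

The function $\rho/(1-\rho)-e^{-\rho/8}$ vanishes at $\rho_T$, and its derivative on $[0,\frac12]$ lies in $(0,5)$. The lemma now follows from \eqref{eq:jensengap}.
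\end{proof}

\subsection{The Interaction Matrix}

Fix $\gamma$ as in Lemma~\ref{lem:biclique}. Let $\delta>0$ be a sufficiently small rational constant, and let $J$ be a rational number with
\begin{equation}\label{eq:J}
\big|J-\big(1-(2\rho_T+\gamma)\delta\big)\big|\leq\delta^2.
\end{equation}
We then take $\Delta_0\geq\delta^{-8}$ sufficiently large, and $\Delta\geq\Delta_0$.

The spins are the pairs $(x,s)\in[2k]\times\{-1,+1\}$. With $a(x)=1+\delta\chi(x)$, define
\begin{equation}\label{eq:B}
B_{(x,s),(y,t)}=A_{xy}-\frac{J}{\Delta}\,a(x)a(y)\,st-\frac{1}{\Delta^3}\,\one[(x,s)=(y,t)].
\end{equation}
All entries are at least $1/3$. The matrix $\one\one^{\intercal}-\B$ is a sum of two positive semidefinite matrices and a positive multiple of the identity. So $\B$ is negative definite on the hyperplane orthogonal to $\one$, and it has $16\Delta-1$ negative eigenvalues. Its Perron eigenvalue is positive. Thus $\B$ is antiferromagnetic. The last term of \eqref{eq:B} serves only to make $\B$ non-singular.

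\section{Tree Recursions and Strong Spatial Mixing}\label{sec:tree}

\subsection{The Form of the Messages}

Let $d=\lfloor(1+\delta^2)\Delta\rfloor$. A \emph{message} is a non-negative vector $\nu$ indexed by the spins, with total mass at most $1$. We associate with it
\[
p(x)=\chi(x)\sum_s\nu(x,s),\qquad M=\sum_{x,s}a(x)\,s\,\nu(x,s),\qquad D=\|p-p^*\|_1,
\]
where $p^*(x)=\chi(x)\rho_T/k$. Note that $|M|\leq1+\delta$ and $D\leq2$. The tree recursion maps messages $\nu_1,\dots,\nu_d$ to the probability vector
\begin{equation}\label{eq:rec}
\nu(x,s)\propto\prod_{j=1}^dF_j(x,s),\qquad
F_j(x,s)=1-\frac{p_j(x)}2-\frac{J}{\Delta}a(x)sM_j-\frac{\nu_j(x,s)}{\Delta^3}.
\end{equation}
A missing child is represented by the zero message. We write
\[
h=\frac J\Delta\sum_jM_j,\qquad \bar D=\frac1d\sum_jD_j,
\]
and note that $|h|\leq2$.

\begin{lemma}\label{lem:form}
For arbitrary messages $\nu_1,\dots,\nu_d$, there are probability vectors $\pi$ on $[2k]$ and $\beta$ on $\{-1,+1\}$, with $\pi(x)\leq1/k$ for all $x$, such that the output of \eqref{eq:rec} satisfies
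\begin{equation}\label{eq:product}
\nu(x,s)=\pi(x)\beta(s)+O(\delta/k).
\end{equation}
Moreover,
\begin{equation}\label{eq:D}
4D\leq\bar D+O(\delta).
\end{equation}
\end{lemma}

\begin{proof}
Let $w(x)=\prod_j(1-p_j(x)/2)$ and $P(x)=\sum_jp_j(x)\leq d$. We have
\[
\log\frac{F_j(x,s)}{1-p_j(x)/2}=-\frac J\Delta a(x)sM_j+O\Big(\frac{p_j(x)}{\Delta}+\frac1{\Delta^2}\Big).
\]
Summing over $j$ and using $w(x)\leq e^{-P(x)/2}$, we obtain
\[
\prod_jF_j(x,s)=w(x)e^{-ha(x)s}\Big(1+O\Big(\frac{1+P(x)}{\Delta}\Big)\Big)=w(x)e^{-hs}+O(\delta).
\]
Inert colors have $w(x)=1$, so $\sum_xw(x)\geq k$. This gives \eqref{eq:product} with $\pi\propto w$ and $\beta(s)\propto e^{-hs}$.

For \eqref{eq:D}, let $w^*(x)=(1-p^*(x)/2)^d$ and $\pi^*\propto w^*$. On the active colors $w^*(x)=e^{-\rho_T/8}+O(\delta^2)$, so \eqref{eq:rhoT} gives $\|\chi\pi^*-p^*\|_1=O(\delta^2)$. The factors of $w$ and $w^*$ lie in $[0,1]$, and therefore $\|w-w^*\|_1\leq\frac12\sum_jD_j$. Hence
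\[
\|\pi-\pi^*\|_1\leq\frac2k\|w-w^*\|_1\leq\frac dk\bar D=\frac{\bar D}4+O(\delta^2).
\]
Finally, $\|p-\chi\pi\|_1=O(\delta)$ by \eqref{eq:product}.
\end{proof}

Call a message \emph{spread} if all its entries are at most $2/k$. By \eqref{eq:product}, every output of the recursion is spread.

\subsection{Contraction}

Suppose now that the messages depend differentiably on a real parameter, and denote derivatives by dots. For absolute constants $C_1,C_2$ chosen below, define
\[
\|\dot\nu\|_\nu=\max\Big\{\frac{|\dot M|}{1-\delta D},\ \frac{k\|\dot p\|_\infty}{C_1\delta},\ \frac{k\|\dot\nu\|_\infty}{C_2}\Big\}.
\]
The weight $1-\delta D$ is what compensates for boundary conditions that increase the density of active colors.

\begin{lemma}\label{lem:contraction}
Suppose that each $\nu_j$ is spread or has $\dot\nu_j=0$, and let $R=\max_j\|\dot\nu_j\|_{\nu_j}$. Then the output of \eqref{eq:rec} satisfies
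\[
\|\dot\nu\|_\nu\leq(1-\gamma\delta/2)\,R.
\]
\end{lemma}

\begin{proof}
The implicit constants below do not depend on $C_1,C_2$, provided that $C_1\delta\leq1$ and $C_2\leq\Delta$. We choose $C_1,C_2$ first and then $\delta$.

We have $\dot F_j=O(R/\Delta)$, and $F_j=1+O(1/\Delta)$ whenever $\dot\nu_j\neq0$. Therefore
\begin{equation}\label{eq:xi}
\xi(x,s):=\sum_j\frac{\dot F_j(x,s)}{F_j(x,s)}=-\dot h\,a(x)s-b(x)+O(\delta^2R),
\qquad b(x):=\frac12\sum_j\dot p_j(x).
\end{equation}
By the definition of $R$,
\begin{equation}\label{eq:hb}
|\dot h|\leq J\frac d\Delta(1-\delta\bar D)R,\qquad \|b\|_\infty\leq\frac{d}{2k}C_1\delta R.
\end{equation}
For every function $\varphi$ of the spin, the derivative of $\E_\nu\varphi$ is $\Cov_\nu(\varphi,\xi)$. We bound the three terms of the norm in turn.

\emph{The full message.} Since $\nu$ is spread and $\|\xi\|_\infty=O(R)$, we have $k\|\dot\nu\|_\infty=O(R)$. This is at most $C_2R/2$ if $C_2$ is large enough.

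\emph{The colors.} Let $y$ be an active color. By \eqref{eq:product} and $a=1+O(\delta)$,
\[
\Cov_\nu\big(\one[x=y],\,a(x)s\big)=O(\delta/k),\qquad p(y)\leq\frac{1+O(\delta)}k.
\]
So \eqref{eq:xi} and \eqref{eq:hb} give
\[
k|\dot p(y)|\leq O(\delta R)+2(1+O(\delta))\|b\|_\infty\leq O(\delta R)+\tfrac13C_1\delta R.
\]
This is at most $C_1\delta R/2$ if $C_1$ is large enough.

\emph{The magnetization.} By \eqref{eq:product}, $\Cov_\nu(a(x)s,b(x))=O(\delta\|b\|_\infty)=O(C_1\delta^2R)$. Also,
\[
\Var_\nu(a(x)s)\leq\E_\nu\,a(x)^2=1+(2\delta+\delta^2)\|p\|_1\leq1+2\delta\rho_T+2\delta D+O(\delta^2).
\]
Combining these bounds with \eqref{eq:J}, \eqref{eq:hb} and then \eqref{eq:D}, we obtain
\begin{align*}
|\dot M|&\leq\big(1-\gamma\delta+2\delta D-\delta\bar D+O(C_1\delta^2)\big)R\\
&\leq\big(1-\gamma\delta-\delta D+O(C_1\delta^2)\big)R.
\end{align*}
For small $\delta$ this is at most $(1-\gamma\delta/2)(1-\delta D)R$.
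\end{proof}

\subsection{Proof of Item~\ref{it:ssm} of Theorem~\ref{thm:main}}\label{sec:ssmproof}

Take $c=\delta^2$. Consider a finite tree of maximum degree at most $d$, rooted at $v$, and configurations $\tau,\tau'$ that agree at all depths less than $\ell$. We may assume that $\ell\geq2$ and that $v$ is not pinned.

The message of a vertex $u$ is its conditional marginal in the subtree rooted at $u$. It is a point mass if $u$ is pinned. Otherwise it is obtained from the messages of the children by \eqref{eq:rec}, and so it is spread.

At depth $\ell-1$, interpolate linearly between the messages under $\tau$ and under $\tau'$. Compute the messages of the unpinned vertices at smaller depths by \eqref{eq:rec}. Along this interpolation the pinned vertices have constant messages and the unpinned vertices have spread messages. At depth $\ell-1$ we have $\|\dot\nu_u\|_{\nu_u}=O(1/\delta)$. By Lemma~\ref{lem:contraction}, at every point of the interpolation,
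\[
\|\dot\nu_v\|_1\leq4k\|\dot\nu_v\|_\infty\leq O(1/\delta)\,(1-\gamma\delta/2)^{\ell-1}.
\]
Integrating gives strong spatial mixing. \qed

\section{Reduction from \MC}\label{sec:reduction}

\subsection{The Construction}

Let $H$ be a cubic graph on the vertex set $[m]$. Choose an integer $r\in[\delta^2\Delta,\delta^2\Delta+3]$ such that $N=\Delta-r$ is divisible by $3$. We construct a graph $G$ on $n=2Nm$ vertices.
\begin{enumerate}
\item For each $i\in[m]$, take a copy of $K_{N,N}$ with sides $L_i$ and $R_i$. We call it the \emph{gadget} of $i$.
\item Split $L_i$ into three parts $L_{i,e}$ of size $N/3$, indexed by the edges $e$ of $H$ at $i$. Split $R_i$ in the same way.
\item For each edge $e=\{i,j\}$ of $H$, place an $r$-regular bipartite graph between $L_{i,e}$ and $L_{j,e}$, and another between $R_{i,e}$ and $R_{j,e}$. We call these edges \emph{links}.
\end{enumerate}
The graph $G$ is $\Delta$-regular. A triangle would have to contain two links with a common endpoint. Their other endpoints lie on the same side of one gadget and are not adjacent. So $G$ is triangle-free.

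Both $G$ and $K_{\Delta,\Delta}$ contain induced copies of $K_{N,N}$ through every vertex. By Item~\ref{it:comp} of Lemma~\ref{lem:dobrushin}, under $\mu_G^{\A}$ we have
\begin{equation}\label{eq:density}
\E\chi(x_u)=\rho_K+O(\delta^2)\qquad\text{for every vertex }u.
\end{equation}

The following lemma expresses the free energy of $G$ in terms of the maximum cut of $H$.

\begin{lemma}\label{lem:free}
There are numbers $\Phi$ and $\Gamma=\Theta(\delta^3)$, independent of $H$, such that
\[
\log Z_G^{\B}=\log Z_G^{\A}+N\big(\Phi\,m+\Gamma\cdot\MC(H)+O(\delta^4m)\big).
\]
\end{lemma}

\begin{proof}[Proof of Item~\ref{it:hard} of Theorem~\ref{thm:main}]
There is an absolute constant $c_1>0$ such that it is NP-hard to estimate the maximum cut of an $m$-vertex cubic graph within additive error $c_1m$ \cite{AK,BK}. Let $\varepsilon=\delta^4$, and suppose that $Z_G^{\B}$ can be approximated within a factor $2^{\varepsilon n}$.

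We can approximate $Z_G^{\A}$ by Item~\ref{it:fpras} of Lemma~\ref{lem:dobrushin}. The numbers $\Phi$ and $\Gamma$ are constants of the spin system, so rational approximations to them can be built into the algorithm. Lemma~\ref{lem:free} then determines $\MC(H)$ within additive error $O(\delta m)$. This is less than $c_1m$ for small $\delta$. Hence $\mathrm{NP}\subseteq\mathrm{BPP}$, which implies NP=RP.
\end{proof}

The rest of this section proves Lemma~\ref{lem:free}. Expectations without a subscript are over $x\sim\mu_G^{\A}$, and we write $a_u=a(x_u)$.

\subsection{Separating the Colors from the Ising Spins}

For a coloring $x$, let
\[
Y(x)=\sum_{s\in\{\pm1\}^{V(G)}}\exp\Big(-\frac J\Delta\sum_{\{u,v\}\in E(G)}a_ua_vs_us_v\Big).
\]

\begin{lemma}\label{lem:separate}
We have $\log Z_G^{\B}=\log Z_G^{\A}+\log\E Y+O(\delta^4n)$.
\end{lemma}

\begin{proof}
Write $Z_G^{\B}=Z_G^{\A}\,\E\widetilde Y$, where $\widetilde Y(x)$ is the sum over $s$ of the product of the edge ratios $B/A$. On each edge,
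\[
\log\frac{B_{(x_u,s_u),(x_v,s_v)}}{A_{x_ux_v}}=-\frac J\Delta a_ua_vs_us_v+O(\Delta^{-2})+O(\Delta^{-1})\,\one[x_u=x_v\leq k].
\]
Let $\mono(x)$ be the number of edges whose endpoints have the same active color. Then
\[
\log\widetilde Y=\log Y+O\big((n+\mono(x))/\Delta\big),
\]
and both $Y$ and $\widetilde Y$ always lie between $e^{-O(n)}$ and $e^{O(n)}$.

Jensen's inequality for a uniformly random coloring gives $Z_G^{\A}\geq(2k)^n2^{-|E(G)|/(4k)}$. Thus
\[
\E\,2^{\mono}=(2k)^n/Z_G^{\A}\leq2^n,
\]
and the event $\mono(x)>n\sqrt\Delta$ has probability at most $2^{n-n\sqrt\Delta}$. For large $\Delta$, this event contributes at most half of each of $\E Y$ and $\E\widetilde Y$. Outside it, $\log\widetilde Y=\log Y+O(n/\sqrt\Delta)$. The lemma follows because $\Delta\geq\delta^{-8}$.
\end{proof}

\subsection{The Phases of a Gadget}

Replace $s_u$ by $-s_u$ on all the sets $R_i$. This makes the edges inside gadgets ferromagnetic and leaves the links antiferromagnetic. Set $J'=JN/\Delta=J+O(\delta^2)$ and
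\[
\alpha_i=\frac1N\sum_{u\in L_i}a_us_u,\qquad
\beta_i=\frac1N\sum_{u\in R_i}a_us_u,\qquad
\Lambda=-\frac J\Delta\sum_{\text{links }\{u,v\}}a_ua_vs_us_v.
\]
Then $Y(x)=\sum_s\exp\big(NJ'\sum_i\alpha_i\beta_i+\Lambda\big)$. We linearize the gadget term using the identity
\begin{equation}\label{eq:linearize}
J'\alpha\beta=h(\alpha+\beta)-\frac{h^2}{J'}+J'\Big(\alpha-\frac h{J'}\Big)\Big(\beta-\frac h{J'}\Big).
\end{equation}
The free energy of one gadget will be described by the following function of $z=h^2$:
\[
f(z)=2(1-\rho_K)\log\cosh\sqrt z+2\rho_K\log\cosh\big((1+\delta)\sqrt z\big)-\frac z{J'}.
\]

\begin{lemma}\label{lem:f}
On $[0,4]$, the function $f$ attains its maximum at a point $z_*=\Theta(\delta)$. There is an absolute constant $c_2>0$ such that $f(z)\leq f(z_*)-c_2(z-z_*)^2$ on this interval.
\end{lemma}

\begin{proof}
The product formula for $\cosh$ gives
\[
\log\cosh\sqrt z=\sum_{j\geq1}\log\Big(1+\frac{4z}{(2j-1)^2\pi^2}\Big).
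\]
So $-f''=\Theta(1)$ on $[0,4]$. By \eqref{eq:J},
\[
f'(0)=1+(2\delta+\delta^2)\rho_K-\frac1{J'}=(2\rho_K-2\rho_T-\gamma)\delta+O(\delta^2).
\]
Lemma~\ref{lem:biclique} shows that this lies in $[\gamma\delta/2,3\delta]$, and both claims follow.
\end{proof}

Thus a gadget has two phases, $h=\pm\sqrt{z_*}$. This is where the inequality $\rho_K>\rho_T$ is used.

For $\mathbf h\in[-2,2]^m$ and a coloring $x$, let $\E_{\mathbf h,x}$ denote expectation over independent Ising spins, where $s_u$ has mean $\tanh(h_ia_u)$ for $u\in L_i\cup R_i$. Let
\[
Q_{\mathbf h}(x)=2^n\prod_{i=1}^m\Big(e^{-Nh_i^2/J'}\prod_{u\in L_i\cup R_i}\cosh(h_ia_u)\Big).
\]
For every function $\Psi$ of the Ising spins,
\begin{equation}\label{eq:tilt}
\sum_s\exp\Big(N\sum_i\big(h_i(\alpha_i+\beta_i)-h_i^2/J'\big)\Big)\Psi(s)=Q_{\mathbf h}(x)\,\E_{\mathbf h,x}\Psi.
\end{equation}
Define
\[
\zeta=\frac{2Jr}{3\Delta}=\Theta(\delta^2),\qquad \err(\mathbf h)=N\sum_i\big(\delta^4+\delta^2h_i^4\big).
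\]
We will use that $\delta^3h^2\leq\delta^4+\delta^2h^4$.

\begin{lemma}\label{lem:estimates}
Let $\mathbf h\in[-2,2]^m$.
\begin{enumerate}
\item For every $x$, both $\E_{\mathbf h,x}\Lambda$ and $\log\E_{\mathbf h,x}e^{\Lambda}$ equal
\[
-N\zeta\sum_{\{i,j\}\in E(H)}h_ih_j+O(\err(\mathbf h)).
\]
\item Both $\E\log Q_{\mathbf h}$ and $\log\E Q_{\mathbf h}$ equal
\[
n\log2+N\sum_if(h_i^2)+O(\err(\mathbf h)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each edge of $H$ corresponds to $2rN/3$ links. For $u$ in gadget $i$ we have
\[
\E_{\mathbf h,x}[a_us_u]=h_i\big(1+O(\delta+h_i^2)\big).
\]
This gives the estimate for $\E_{\mathbf h,x}\Lambda$. Flipping one spin changes $\Lambda$ by $O(r/\Delta)=O(\delta^2)$. The bounded differences inequality therefore gives $0\leq\log\E_{\mathbf h,x}e^\Lambda-\E_{\mathbf h,x}\Lambda\leq O(\delta^4n)$.

For the second part, write $\log\cosh(h_ia_u)=\log\cosh h_i+\psi_i\,\chi(x_u)$, where
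\[
\psi_i=\log\cosh((1+\delta)h_i)-\log\cosh h_i=O(\delta h_i^2).
\]
By \eqref{eq:density}, $\E\log Q_{\mathbf h}$ has the stated form, with error $O(N\delta^3\sum_ih_i^2)$. By Jensen's inequality and Item~\ref{it:conc} of Lemma~\ref{lem:dobrushin},
\[
0\leq\log\E Q_{\mathbf h}-\E\log Q_{\mathbf h}\leq2N\sum_i\psi_i^2=O\Big(N\delta^2\sum_ih_i^4\Big).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:free}}

We prove that
\begin{equation}\label{eq:EY}
\log\E Y=n\log2+N\Big(mf(z_*)+\zeta z_*\big(2\,\MC(H)-\tfrac32m\big)+O(\delta^4m)\Big).
\end{equation}
Together with Lemma~\ref{lem:separate}, this gives Lemma~\ref{lem:free} with $\Gamma=2\zeta z_*=\Theta(\delta^3)$. Note that $2\,\MC(H)-\frac32m$ is the maximum of $-\sum_{\{i,j\}\in E(H)}\omega_i\omega_j$ over $\omega\in\{\pm1\}^m$.

\paragraph{Upper bound.}
Let $\mathcal G$ be the set of multiples of $1/N$ in $[-2,2]$. For every $(x,s)$ and every $i$, some $h_i\in\mathcal G$ is within $1/N$ of $J'(\alpha_i+\beta_i)/2$. For this choice, the last term of \eqref{eq:linearize} is
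\[
J'\Big(\frac{\alpha_i+\beta_i}2-\frac{h_i}{J'}\Big)^2-J'\Big(\frac{\alpha_i-\beta_i}2\Big)^2\leq O(N^{-2}).
\]
Hence \eqref{eq:tilt} gives
\[
Y(x)\leq e^{O(m)}\sum_{\mathbf h\in\mathcal G^m}Q_{\mathbf h}(x)\,\E_{\mathbf h,x}e^\Lambda.
\]
The number of terms is $e^{O(m\log N)}=e^{O(\delta^4Nm)}$. By Lemma~\ref{lem:estimates},
\begin{equation}\label{eq:upper}
\log\E Y\leq n\log2+\max_{\mathbf h}\Big\{N\sum_if(h_i^2)-N\zeta\sum_{\{i,j\}\in E(H)}h_ih_j+O(\err(\mathbf h))\Big\}.
\end{equation}

Fix $\mathbf h$. Let $t_i=|h_i^2-z_*|$, and let $\omega_i\in\{\pm1\}$ be the sign of $h_i$, chosen arbitrarily if $h_i=0$. Since $|h_ih_j|$ lies between $h_i^2$ and $h_j^2$, we have
\[
|h_ih_j-z_*\omega_i\omega_j|\leq t_i+t_j.
\]
Also $\delta^2h_i^4=O(\delta^4+\delta^2t_i^2)$. By Lemma~\ref{lem:f}, the expression in braces in \eqref{eq:upper}, divided by $N$, is at most
\[
mf(z_*)-\zeta z_*\sum_{\{i,j\}\in E(H)}\omega_i\omega_j+\sum_i\Big(-c_2t_i^2+3\zeta t_i+O(\delta^2t_i^2+\delta^4)\Big).
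\]
For small $\delta$, each term of the last sum is at most $O(\zeta^2+\delta^4)=O(\delta^4)$. This proves the upper bound in \eqref{eq:EY}.

\paragraph{Lower bound.}
Let $\omega$ be a maximum cut of $H$, and set $h_i=\omega_i\sqrt{z_*}$. Then $\err(\mathbf h)=O(\delta^4Nm)$. Define
\[
\Xi=NJ'\sum_i\Big(\alpha_i-\frac{h_i}{J'}\Big)\Big(\beta_i-\frac{h_i}{J'}\Big).
\]
By \eqref{eq:linearize} and \eqref{eq:tilt}, $Y(x)=Q_{\mathbf h}(x)\,\E_{\mathbf h,x}e^{\Lambda+\Xi}$. Jensen's inequality gives
\[
\log\E Y\geq\E\log Q_{\mathbf h}+\E\,\E_{\mathbf h,x}\Lambda+\E\,\E_{\mathbf h,x}\Xi.
\]
By Lemma~\ref{lem:estimates}, the first two terms give the right-hand side of \eqref{eq:EY}. It remains to show that the third is $O(\delta^4Nm)$.

The equation $f'(z_*)=0$ reads
\[
(1-\rho_K)\tanh h_i+\rho_K(1+\delta)\tanh((1+\delta)h_i)=\frac{h_i}{J'}.
\]
Consider the joint distribution in which $x\sim\mu_G^{\A}$ and the Ising spins are then drawn as in $\E_{\mathbf h,x}$. By \eqref{eq:density} and the last display, $\alpha_i$ has mean $h_i/J'+O(\delta^2)$. Its conditional variance given $x$ is $O(1/N)$. Its conditional mean depends on $N$ colors, each of which changes it by $O(1/N)$, so that mean has variance $O(1/N)$ by Lemma~\ref{lem:dobrushin}. Thus $\alpha_i-h_i/J'$ has second moment $O(\delta^4)$, and the same holds for $\beta_i-h_i/J'$. The Cauchy--Schwarz inequality completes the proof. \qed

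\section{Trees of Unbounded Degree}\label{sec:alltrees}

To prove Theorem~\ref{thm:alltrees}, we add a spin $\bot$ that is negligible at vertices of degree at most $\Delta$ and takes over at vertices of larger degree. Let $b$ be a perfect square, sufficiently large in terms of $\Delta$. Extend $\B$ to a matrix $\B'$ by
\[
B'_{\bot\bot}=b^2,\qquad B'_{\bot,(x,s)}=B'_{(x,s),\bot}=b,
\]
and give $\bot$ the external field $b^{-\Delta-1/2}$.

Dividing the row and the column of $\bot$ by $b$ gives a congruent matrix $\widetilde\B$, in which that row and column consist of ones. The matrix $\one\one^{\intercal}-\widetilde\B$ is positive semidefinite, and its kernel is spanned by the coordinate vector of $\bot$. So $\widetilde\B$ is negative definite on the hyperplane orthogonal to $\one$, and $\B'$ is antiferromagnetic. The system is equivalent to the one with matrix $\widetilde\B$ in which $\bot$ has field $\lambda_v=b^{\deg(v)-\Delta-1/2}$ at the vertex $v$.

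\begin{proof}[Proof of Theorem~\ref{thm:alltrees}]
On a $\Delta$-regular graph, $Z_G^{\B'}=\sum_{U\subseteq V}b^{-|U|/2}Z_{G-U}^{\B}$. The entries of $\B$ are at least $1/3$, so $Z_{G-U}^{\B}\leq3^{\Delta|U|}Z_G^{\B}$. Hence
\[
Z_G^{\B}\leq Z_G^{\B'}\leq\big(1+3^\Delta b^{-1/2}\big)^nZ_G^{\B},
\]
and the hardness follows from Theorem~\ref{thm:main} when $b$ is large.

For strong spatial mixing, take as the message of a vertex the restriction of its subtree marginal to the spins other than $\bot$. For an unpinned vertex $v$ the recursion becomes
\[
\nu'(x,s)=\frac{\prod_jF_j(x,s)}{S+\lambda_v},\qquad S=\sum_{x,s}\prod_jF_j(x,s),
\]
with $F_j$ as in \eqref{eq:rec}. It suffices to show that $\nu'$ is spread and that Lemma~\ref{lem:contraction} holds for it with factor $1-\gamma\delta/4$. The argument of Section~\ref{sec:ssmproof} then applies to every finite tree.

Suppose that $\deg(v)\leq\Delta$. Then $\nu'=(1-\eta)\nu$, where $\nu$ is the output of \eqref{eq:rec} and $\eta=\lambda_v/(S+\lambda_v)$. We have $S\geq1$, so $\eta\leq b^{-1/2}$. By \eqref{eq:xi}, $|\dot\eta|\leq\eta\|\xi\|_\infty=O(b^{-1/2}R)$. Thus $\nu'$ is spread, and
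\[
\|\dot\nu'\|_{\nu'}\leq\big(1-\gamma\delta/2+C_\Delta b^{-1/2}\big)R
\]
for a constant $C_\Delta$ independent of $b$.

Suppose instead that $\deg(v)=t>\Delta$. Every $F_j$ is at most $1+O(1/\Delta)$, and $\dot F_j/F_j=O(R/\Delta)$. Therefore
\[
\|\nu'\|_\infty\leq e^{O(t/\Delta)}\,b^{\Delta+1/2-t},\qquad
\|\dot\nu'\|_\infty\leq O(tR/\Delta)\,\|\nu'\|_\infty.
\]
As $b\rightarrow\infty$, the quantity $t\,e^{O(t/\Delta)}b^{\Delta+1/2-t}$ tends to zero uniformly over integers $t>\Delta$. So for large $b$ the message is spread and $\|\dot\nu'\|_{\nu'}\leq R/2$.
\end{proof}

\section{A Tractable System in the Non-Uniqueness Region}\label{sec:easy}

\begin{proof}[Proof of Proposition~\ref{prop:easy}]
Take the spins $\{-1,0,+1\}$, with
\[
B_{st}=1-\tfrac12st-\tfrac14s^2t^2,\qquad \lambda_0=1,\qquad \lambda_{\pm1}=\lambda=(5/4)^{-\lceil3\Delta/4\rceil}.
\]
Equal non-zero spins have interaction $1/4$, opposite non-zero spins have interaction $5/4$, and all other interactions are $1$. The matrix is positive and is negative definite on the hyperplane orthogonal to $\one$, so it is antiferromagnetic.

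Let $\mathcal U$ be the set of distributions that give mass at least $0.99$ to the spin $-1$. Suppose that the $\Delta-1$ children of a vertex have a common marginal in $\mathcal U$. The unnormalized weights of $+1$, $0$ and $-1$ at that vertex are then at least $\lambda\cdot1.2375^{\Delta-1}$, exactly $1$, and at most $\lambda$, respectively. The first of these tends to infinity with $\Delta$. So, for large $\Delta$, the tree recursion followed by negation of the spins maps $\mathcal U$ into itself. Brouwer's theorem gives a fixpoint of this map, which is an orbit of period two for the recursion. This orbit yields two distinct semi-translation invariant Gibbs measures on $\TreeD$.

For the algorithm, group the configurations by the connected components of their set of non-zero spins. This expresses $Z_G^{\B}$ as a polymer partition function. The polymers are the connected vertex sets $S$, and two polymers are compatible if they are disjoint and non-adjacent. The weight of $S$ is computable in time $e^{O(|S|)}$, and it is at most
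\[
\big(2\lambda(5/4)^{\Delta/2}\big)^{|S|}\leq\big(2\,(5/4)^{-\Delta/4}\big)^{|S|}.
\]
There is an absolute constant $C$ such that polymer models of this form with weights at most $(C\Delta)^{-|S|}$ admit an $\fptas$, obtained by truncating the cluster expansion \cite{HPR,JKP}. Our weights satisfy this bound for large $\Delta$.
\end{proof}

\end{document}
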